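\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\begin{document}

\title{Ratios and correlations of zeros of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

In 1973 Montgomery \cite{Mo} published his conjecture that the zeros of the Riemann zeta-function have the pair correlation of the eigenvalues of a large random unitary matrix. Rudnick and Sarnak \cite{RS} confirmed the corresponding prediction for $n$-correlation when the Fourier transform of the test function is supported in $\sum|\xi_j|<2$. Only diagonal terms contribute in this range. It is too small to distinguish random matrix statistics from those of a configuration whose gaps are all multiples of $1/2$ (see \cite{LR}).

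Bogomolny and Keating \cite{BK} found heuristically the arithmetic lower order terms, including the oscillating ones which govern the correlations outside that range. Conrey and Snaith \cite{CS} obtained all of these terms, for every $n$, from the ratios conjecture of Conrey, Farmer and Zirnbauer \cite{CFZ}. Their formula consists of a diagonal term and of `swap' terms, which come from the functional equation.

Few cases of the ratios conjecture have been established over the rationals. \v Cech \cite{Ce} treated one quadratic Dirichlet $L$-function divided by another. Ye \cite{Ye} has recently obtained the leading asymptotic for two zeta-functions divided by two, in a restricted range of shifts. For an arbitrary number of factors there is the work of Wang \cite{Wa} over function fields.

More is known about zeros after an average over all primitive Dirichlet characters of conductor about $Q$. \"Ozl\"uk \cite{Oz} and Chandee, Lee, Liu and Radziwi\l\l{} \cite{CLLR} doubled Montgomery's range. Chandee and Lee \cite{CL} found the leading term of the $n$-level statistics for $\sum|\xi_j|<4$. Baluyot and Turnage-Butterbaugh \cite{BT} obtained the one-swap terms for Dirichlet polynomials that approximate products of $L$-functions, without denominators.

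In this paper we prove the ratios formula for this family, averaged over conductors $q\asymp Q$ and heights $|t|\ll T$, with any number of $L$-functions in the numerator and in the denominator. If the shifts have real parts in $[\kappa,\frac14)$, the relative error is $(Q^2T)^{-2\kappa+\epsilon}$ (Theorem \ref{theo:ratios}). The leading swap terms have relative size $(QT)^{-2\kappa}$, so they stand above the error as soon as $Q$ exceeds any fixed positive power of $T$. For bounded $T$ and $\kappa\ge\frac18$ we obtain the square-root error term of the conjecture. Up to three pairs of numerators may be placed on the critical line without losing the power saving (Theorem \ref{theo:line}).

It follows that the formula of Conrey and Snaith holds in this family for every $n$, with all of its lower order terms and with a power saving, for test functions whose Fourier transform is supported in
\[
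\sum_j|\xi_j|<2+\frac{2\log Q}{\log QT}
\]
(Theorem \ref{theo:corr} and Corollary \ref{cor:band}). In the final section we write out the pair correlation.

The change to the complementary divisor on which the proof rests is that of the asymptotic large sieve of Conrey, Iwaniec and Soundararajan \cite{ALS,CIS}. That additive correlations should produce the one-swap terms of a ratio was observed by Conrey and Keating \cite{CK}. We organize the argument around one kernel, estimated at the two edges of a strip (Lemma \ref{lem:kernel}), and one local identity which does not depend on the number of factors (Lemma \ref{lem:residue}).

These results fall short of the full conjectures. They say nothing new about $\zeta(s)$ or about any single $L$-function, the denominators stay at a fixed distance from the critical line, and the support remains restricted.

We assume the Generalized Riemann Hypothesis (GRH) for Dirichlet $L$-functions in all that follows. A proof has been announced by Alp\"oge \cite{Al}; only the statement is used here.

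\section{Background and notation}

\subsection{Dirichlet $L$-functions}
Let $\chi$ be primitive modulo $q$, with $\chi(-1)=(-1)^{\fa}$ and $\fa\in\{0,1\}$. The functional equation reads
\begin{equation}\label{eq:fe}
L(\tfrac12+z,\chi)=\varepsilon_\chi\, q^{-z}\cX_\fa(z)L(\tfrac12-z,\overline\chi),
\end{equation}
where $\varepsilon_\chi\varepsilon_{\overline\chi}=1$ and
\begin{equation}\label{eq:X}
\cX_\fa(z)=\cX_\fa(-z)^{-1}=2(2\pi)^{z-\frac12}\Gamma(\tfrac12-z)\cos\tfrac\pi2(\tfrac12-z-\fa).
\end{equation}
The non-trivial zeros are written $\frac12+i\gamma_j$, with multiplicity. Their mean density at height $v$ is $\ell_\chi(v)/2\pi$, where
\[
\ell_\chi(v)=\log q-\frac{\cX_\fa'}{\cX_\fa}(iv).
\]
We use the classical consequence of GRH that, for every non-principal character $\psi$ modulo $l$,
\begin{equation}\label{eq:lind}
L(z,\psi)^{\pm1}\ll_\epsilon \big(l(1+|z|)\big)^{\epsilon}\qquad(\Re z\ge\tfrac12+\epsilon).
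\end{equation}
The same holds for $\zeta(z)$ away from its pole.

A star on a sum restricts it to primitive characters, and $\varphi^*(q)$ is their number. For $(mn,q)=1$ we have
\begin{equation}\label{eq:orth}
\sideset{}{^*}\sum_{\chi\bmod q}\chi(m)\overline\chi(n)=\sum_{\substack{cd=q\\ d\mid m-n}}\mu(c)\varphi(d).
\end{equation}
In particular each parity occurs $\frac12\varphi^*(q)+O(1)$ times.

\subsection{Weights}\label{sect:weights}
Let $Q,T\ge1$. Let $W$ be smooth and compactly supported in $(1,2)$, with Mellin transform $\widetilde W$. We call a pair $(\Psi_0,\Psi_1)$ \emph{admissible} if the functions $\Psi_\pm=\frac12(\Psi_0\pm\Psi_1)$ are holomorphic in $|\Im t|\le\frac14$ and satisfy there, for all $j,k\ge0$,
\[
\Psi_+^{(j)}(t)\ll_{j,k}(1+|t|)^{-j}(1+|t|/T)^{-k},\qquad \Psi_-^{(j)}(t)\ll_{j,k}(1+|t|)^{-k}.
\]
The main example is $\Psi_0(t)=\Psi_1(t)=e^{-(t/T)^2}$. For a function $h(\chi,t)$ we put
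\[
\langle h\rangle=\sum_qW\Big(\frac qQ\Big)\sideset{}{^*}\sum_{\chi\bmod q}\int_{-\infty}^\infty\Psi_\fa(t)h(\chi,t)\,dt .
\]
Thus $\langle1\rangle$ is of size $Q^2T$, and $q=1$ does not occur. Each of our estimates involves only finitely many of the constants in the definition of admissibility, and finitely many derivatives of $W$.

We shall need to multiply the weights by gamma factors. Suppose that $|\Re z_1|$ and $|\Re z_2|$ are at most a constant less than $\frac14$, that $v$ is real, and that $|z_1|,|z_2|,|v|\le Y$ with $Y\ge2$. By Stirling's formula, the $j$th derivatives of
\[
\cX_\fa(z_1+it)\cX_\fa(z_2-it)\quad\text{and}\quad\frac{\cX_\fa'}{\cX_\fa}(it+iv)
\]
in $|\Im t|\le\frac14$ are at most $Y^{O_j(1)}$ times $(1+|t|)^{-\Re(z_1+z_2)-j}$ and $(1+|t|)^{\epsilon-j}$ respectively. In both cases the difference between the two parities decays exponentially for $|t|>2Y$. Multiplication by these factors therefore preserves admissibility, at the cost of $Y^{O(1)}(1+T^{-\Re(z_1+z_2)})$ and $Y^{O(1)}T^\epsilon$ respectively.

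Define $\cK$ on the non-zero reals by
\[
\cK(\pm e^u)=\int_{-\infty}^\infty\Psi_\pm(t)e^{-itu}\,dt .
\]
Then
\begin{equation}\label{eq:K}
\frac{d^j}{du^j}\cK(\pm e^u)\ll_j
\begin{cases}\min(T,1/|u|)^{j+1}&\text{if the sign is $+$ and $|u|\le1$,}\\ e^{-|u|/4}&\text{otherwise.}\end{cases}
\end{equation}
For the first bound, split the $t$-integral smoothly into dyadic ranges and integrate by parts. For the second, when $|u|>1$, move the path to an edge of the strip and integrate by parts $j+2$ times.

\subsection{The ratios conjecture}
We follow the notation of \cite{CS}. Let $A,B,C,D$ be finite multisets of complex numbers, called shifts, and put
\begin{align*}
F(z,\chi)&=\frac{\prod_{\alpha\in A}L(z+\alpha,\chi)}{\prod_{\gamma\in C}L(z+\gamma,\chi)}=\sum_{m}\frac{a(m)\chi(m)}{m^z},\\
G(z,\chi)&=\frac{\prod_{\beta\in B}L(z+\beta,\chi)}{\prod_{\delta\in D}L(z+\delta,\chi)}=\sum_{n}\frac{b(n)\chi(n)}{n^z}.
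\end{align*}
For the trivial character we write $F(z)$ and $G(z)$, with Euler factors $F_p(z)$ and $G_p(z)$. The ratio to be averaged is
\[
\mathcal L_{\chi,t}(A,B;C,D)=F(\tfrac12+it,\chi)\,G(\tfrac12-it,\overline\chi).
\]
Let $Z_\zeta(A,B)=\prod_{\alpha\in A,\beta\in B}\zeta(1+\alpha+\beta)$ and
\[
Z_\zeta(A,B;C,D)=\frac{Z_\zeta(A,B)Z_\zeta(C,D)}{Z_\zeta(A,D)Z_\zeta(B,C)}.
\]
Let $Z_p$ be the reciprocal of the Euler factor at $p$ of this expression, and let $\mathcal A_p=\sum_{j\ge0}a(p^j)b(p^j)p^{-j}$. We set
\[
\cZ_q(A,B;C,D)=Z_\zeta(A,B;C,D)\prod_{p\mid q}Z_p\prod_{p\nmid q}Z_p\mathcal A_p .
\]
When all of the shifts have positive real part this is $\sum_{(n,q)=1}a(n)b(n)/n$. In general, suppose that $\Re\gamma,\Re\delta>0$, $\Re\alpha\ge-\vartheta_1$ and $\Re\beta\ge-\vartheta_2$, where $\vartheta_1,\vartheta_2\ge0$ and $\vartheta=\vartheta_1+\vartheta_2<\frac12$. Then
\begin{equation}\label{eq:Zp}
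Z_p=1+O(p^{-1+\vartheta}),\qquad Z_p\mathcal A_p=1+O(p^{-2+2\vartheta}),
\end{equation}
so that the product converges absolutely. With $S^-=\{-\alpha:\alpha\in S\}$ and $X_{\chi,t}(z)=q^{-z}\cX_\fa(z+it)$, define
\begin{multline}\label{eq:R}
\cR_{\chi,t}(A,B;C,D)\\=\sum_{\substack{S\subset A,\ S'\subset B\\|S|=|S'|}}
\frac{\prod_{\alpha\in S}X_{\chi,t}(\alpha)}{\prod_{\beta\in S'}X_{\chi,t}(-\beta)}\,
\cZ_q(A-S+S'^-,B-S'+S^-;C,D).
\end{multline}
The terms with $|S|=j$ are the $j$-swap terms. The recipe of \cite{CFZ} predicts that $\langle\mathcal L_{\chi,t}\rangle$ equals $\langle\cR_{\chi,t}\rangle$ up to an error which saves the square root of the conductor. For $T=1$ this error is $O(Q^{3/2+\epsilon})$.

\begin{lemma}\label{lem:sym}
Let $|\Re\alpha|,|\Re\beta|<\frac14$ and $\Re\gamma,\Re\delta>0$. After division by $\prod_{\alpha\in A}X_{\chi,t}(\alpha)$, both $\mathcal L_{\chi,t}$ and $\cR_{\chi,t}$ are symmetric functions of the elements of $A+B^-$. Both are holomorphic in the shifts.
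\end{lemma}

\begin{proof}
For $\mathcal L_{\chi,t}$ this follows from (\ref{eq:fe}) and GRH. With $\Xi=A+B^-$, the second quotient is
\[
\sum_{A'\subset\Xi,\ |A'|=|A|}\ \prod_{\alpha\in A'}X_{\chi,t}(\alpha)^{-1}\,\cZ_q(A',(\Xi-A')^-;C,D),
\]
which is symmetric. Its only possible singularities are simple poles along the hyperplanes on which two elements of $\Xi$ coincide. A symmetric function cannot have such a pole.
\end{proof}

\section{Averages of ratios}

\subsection{The ratios theorem}
Let $Y$ be $2$ plus the largest modulus of a shift.

\begin{theorem}\label{theo:ratios}
Fix $0<\kappa\le\kappa_1<\frac14$. If the real parts of all of the shifts lie in $[\kappa,\kappa_1]$, then for $Q,T\ge1$ and $\epsilon>0$,
\[
\big\langle\mathcal L_{\chi,t}(A,B;C,D)\big\rangle=\big\langle\cR_{\chi,t}(A,B;C,D)\big\rangle+O\big(Y^{O(1)}(Q^2T)^{1-2\kappa+\epsilon}\big).
\]
The exponent of $Y$ depends only on the number of shifts.
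\end{theorem}

\begin{remark}
The term which swaps $\alpha$ and $\beta$ carries the factor $Q^2T(QT)^{-\alpha-\beta}$. If $T=1$ and all of the real parts are $\frac18$, then the diagonal term, the one-swap terms and the error have the sizes $Q^2$, $Q^{7/4}$ and $Q^{3/2+\epsilon}$.
\end{remark}

The proof occupies Sections \ref{sect:blocks}--\ref{sect:res}. We fix a small $\epsilon>0$ and allow losses of $O(\epsilon)$ in exponents.

We may suppose that any two elements of $A$, and any two elements of $B$, are at distance $\gg_\epsilon1$. To see this, replace the $j$th elements $\alpha_j,\beta_j$ by $\alpha_j+jz,\beta_j+jz$. Coincidences occur for a bounded number of values of $z$, so some circle $|z|=r$ with $\epsilon\le r\le2\epsilon$ stays at distance $\gg\epsilon$ from all of them. By Lemma \ref{lem:sym} and the maximum principle, it is enough to prove the theorem on that circle.

For such shifts each $\cZ_q$ in (\ref{eq:R}) is $O((qY)^\epsilon)$. The terms with two or more swaps then contribute $O(Y^{O(1)}Q^{2-4\kappa+\epsilon}T^{1-4\kappa})$, and may be discarded.

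\subsection{Dyadic decomposition}\label{sect:blocks}
Let $V$ be smooth and supported in $[\frac12,2]$, with $\sum_{j\in\mathbb Z}V(x/2^j)=1$ for $x>0$. A \emph{block} is a non-zero function
\[
g(x,y)=\frac{\cK(x/y)}{|xy|^{1/2}}\,V\Big(\frac xM\Big)V\Big(\frac{\pm y}N\Big)V\Big(\frac{|x-y|}H\Big),
\]
where $M,N,H$ are integral powers of $2$ and $H\ge1$. We allow $M$ or $N$ to be less than $1$. Put
\[
X=\max(M,N),\qquad U=\frac HX,\qquad
E=\min\Big(T,\frac XH\Big)\Big(\frac{\min(M,N)}X\Big)^{1/4}(MN)^{-\kappa}.
\]
Note that $H\le8X$. For a function $\omega(m,n)$ we write
\[
\cB_g[\omega]=\sum_{m\ge1}\sum_{n\ne0}a(m)b(|n|)g(m,n)\omega(m,n).
\]
In this section $h=|m-n|$, and $w$ is a complex variable with real part $\sigma\in(0,2)$. The symbol $\prec$ means $\ll$ up to a factor $(QTX)^{O(\epsilon)}(Y+|w|)^{O(1)}$, and $O_\prec$ is used in the same way.

By (\ref{eq:lind}), the Dirichlet series for $F(\frac12+it,\chi)$ and $G(\frac12-it,\overline\chi)$, cut off smoothly, converge to these values as the cut-off tends to infinity. Hence
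\begin{equation}\label{eq:start}
\langle\mathcal L_{\chi,t}\rangle=\cK(1)\sum_qW\Big(\frac qQ\Big)\varphi^*(q)\cZ_q(A,B;C,D)+\sum_g\cB_g[\Delta],
\end{equation}
where
\[
\Delta(m,n)=\sum_qW\Big(\frac qQ\Big)\sideset{}{^*}\sum_{\chi\bmod q}\chi(m)\overline\chi(n).
\]
The estimates below show that the sum over blocks converges absolutely. The first term of (\ref{eq:start}) comes from $m=n$. It is the zero-swap term of $\langle\cR_{\chi,t}\rangle$, up to $O(Q^{1+\epsilon})$.

We shall evaluate $\cB_g[\Delta]$ with an error $\prec E\min(Q\sqrt H,Q^2)$, and this is sufficient. Indeed, the sum of $EX^{O(\epsilon)}$ over $\min(M,N)$ is geometric because $\kappa<\frac14$, and the sum over $X$ is then $\ll T(HT)^{-2\kappa+O(\epsilon)}$. The remaining sum is dominated by $H\asymp Q^2$, so that
\begin{equation}\label{eq:total}
\sum_gEX^{O(\epsilon)}\min(Q\sqrt H,Q^2)\ll(Q^2T)^{1-2\kappa+O(\epsilon)}.
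\end{equation}

We need two bounds for a block. The support of $g$ contains $O(MNU/d^2)$ pairs of multiples of $d$, and $a(m),b(m)\ll m^{-\kappa+\epsilon}$. Since $\sqrt{MN}\,U\le H$, it follows that
\begin{equation}\label{eq:trivial}
\cB_g[\omega]\prec EH\qquad\text{if }|\omega(m,n)|\le\gcd(m,n).
\end{equation}
Next, let
\[
\widetilde g_w(z_1,z_2)=\iint g(x,y)|x-y|^{1-w}x^{z_1-1}|y|^{z_2-1}\,dx\,dy .
\]
Take the coordinates $\rho=|xy|^{1/2}$ and $u=\log|x/y|$. By (\ref{eq:K}), the function $g(x,y)|x-y|^{1-w}$ and its derivatives with respect to $\rho\,\partial_\rho$ and $U\partial_u$ are $\prec EH^{1-\sigma}(MN)^{\kappa-1/2}$. Its support has measure $O(1)$ in $\log\rho$ and $O(U)$ in $u$. So, for $z_j=\sigma_j+i\tau_j$ with $\sigma_j$ bounded,
\begin{equation}\label{eq:mellin}
\widetilde g_w(z_1,z_2)\prec
\frac{EH^{1-\sigma}M^{\sigma_1+\kappa-\frac12}N^{\sigma_2+\kappa-\frac12}\,U}{(1+|\tau_1+\tau_2|)^{2}(1+U|\tau_1-\tau_2|)^{2}}.
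\end{equation}

\begin{lemma}\label{lem:grh}
If $c,s\ge1$ are integers and $\psi$ is a non-principal character modulo $l$, then
\[
\cB_g\big[\one_{(mn,c)=1}\one_{s\mid m,\ s\mid n}\,\psi(m/s)\overline\psi(n/s)\,h^{1-w}\big]\prec(cls)^{O(\epsilon)}\frac{EH^{1-\sigma}}s .
\]
\end{lemma}

\begin{proof}
We may suppose that $(s,c)=1$. The series $\sum_{(m,c)=1}a(sm)\psi(m)(sm)^{-z}$ is $s^{-z}F(z,\psi)$ times a product over $p\mid cs$. For $\Re z\ge\frac12-\kappa$ this product is holomorphic and $\ll s^{-\kappa}(cs)^\epsilon$. The same applies to $b$. Use Mellin inversion, move both lines to $\sigma_j=\frac12-\kappa+\epsilon$, and apply (\ref{eq:lind}) and (\ref{eq:mellin}).
\end{proof}

\subsection{The complementary divisor}
By (\ref{eq:orth}), for $m\ne n$,
\begin{equation}\label{eq:Delta}
\Delta(m,n)=\sum_{(c,mn)=1}\frac{\mu(c)}{2\pi i}\int_{(2-\epsilon)}\widetilde W(w)\Big(\frac Qc\Big)^w\Delta_w(m,n)\,dw,
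\end{equation}
where
\[
\Delta_w(m,n)=\sum_{d\mid h,\ (d,mn)=1}\frac{\varphi(d)}{d^w}.
\]
The divisor $d$ and the complementary divisor each give this kernel a principal part. With $\xi=p^{w-2}$, put
\[
\theta_p=1+\frac{\xi-1/p}{p-1},\qquad
\lambda_p(i,j)=\begin{cases}(1-\xi)(p\xi)^{\min(i,j)}&\text{if }i\ne j,\\[2pt]
\big(1-\frac{1-\xi}{p-1}\big)(p\xi)^i&\text{if }i=j.\end{cases}
\]
The two principal parts are
\begin{align*}
P_0(m,n)&=\zeta(w)\prod_{p\mid mn}(1-p^{-w}),\\
P_1(m,n)&=h^{1-w}\zeta(2-w)\prod_{p\mid mn}\lambda_p\big(v_p(m),v_p(n)\big)\prod_{p\nmid mn}\theta_p .
\end{align*}
From the definitions,
\begin{equation}\label{eq:pointwise}
P_0\prec1\quad(\sigma=\epsilon),\qquad P_1\prec\frac{\gcd(m,n)}H\quad(\sigma=2-\epsilon)
\end{equation}
on the support of $g$.

\begin{lemma}\label{lem:kernel}
The function $\Delta_w-P_0-P_1$ is holomorphic and of polynomial growth in $\epsilon\le\sigma\le2-\epsilon$, and
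\[
\cB_g\big[\one_{(mn,c)=1}(\Delta_w-P_0-P_1)\big]\prec c^{O(\epsilon)}\times
\begin{cases}E&\text{if }\sigma=2-\epsilon,\\ EH&\text{if }\sigma=\epsilon.\end{cases}
\]
\end{lemma}

\begin{proof}
At $w=1$ we have $\theta_p=1$ and $\lambda_p(i,j)=1-1/p$, so the poles of $P_0$ and $P_1$ cancel. This gives the first assertion. Let $R=(8X)^4$, which exceeds $h$ on the support of $g$.

Suppose that $\sigma=2-\epsilon$. Then
\[
\Delta_w-P_0=\sum_{d\ge1}d^{-w}\sum_{\substack{\psi\bmod d\\ \psi\ne\psi_0}}\psi(m)\overline\psi(n).
\]
The terms $d\le R$ contribute $\prec c^{O(\epsilon)}E$, by the case $w=1$ of Lemma \ref{lem:grh}. For $d>R$ the inner sum is $0$ or $-1$, so these terms add up to $O(R^{\epsilon-1})\ll1/H$. By (\ref{eq:trivial}) and (\ref{eq:pointwise}), both they and $P_1$ contribute $\prec E$.

Now suppose that $\sigma=\epsilon$. Write $\varphi(d)=\sum_{\nu f=d}\mu(\nu)f$. Since $f\mid m-n$, the condition $(f,mn)=1$ is detected by $\sum_{k\mid(f,m)}\mu(k)$. In terms of $r=h/(\nu f)$ we obtain
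\begin{equation}\label{eq:switch}
\Delta_w=h^{1-w}\sum_{(\nu,mn)=1}\ \sum_{k\mid m}\ \sum_{r\ge1}\frac{\mu(\nu)\mu(k)}{\nu\, r^{1-w}}\,\one_{\nu kr\mid m-n}.
\end{equation}
With $l=\nu kr$ we insert
\[
\one_{l\mid m-n}=\sum_{s\mid l}\frac{\one_{s\mid m,\ s\mid n}}{\varphi(l/s)}\sum_{\psi\bmod l/s}\psi(m/s)\overline\psi(n/s).
\]
Only $s=(m,l)$ can contribute, so the condition $k\mid m$ becomes $k\mid s$.

The principal characters replace $\one_{l\mid m-n}$ by
\[
\pi(l)=\frac{\one_{(m,l)=(n,l)}}{\varphi(l/(m,l))},
\]
which is multiplicative in $l$. Their contribution to (\ref{eq:switch}) is $h^{1-w}$ times an absolutely convergent Euler product. For $p\nmid mn$ its factor is
\[
\sum_{v\ge0}(p\xi)^v\Big(\frac1{\varphi(p^v)}-\frac1{p\,\varphi(p^{v+1})}\Big)=\frac{\theta_p}{1-\xi}.
\]
For $p\mid mn$, with $i=v_p(m)$ and $j=v_p(n)$, its factor is
\[
\sum_{v\ge0}(p\xi)^v\big(\pi(p^v)-\one_{i\ge1}\,\pi(p^{v+1})\big)=\frac{\lambda_p(i,j)}{1-\xi}.
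\]
Here we used that $\pi(p^v)=1$ for $v\le\min(i,j)$, and that for larger $v$ it equals $0$ if $i\ne j$ and $1/\varphi(p^{v-i})$ if $i=j$. Thus the principal characters give exactly $P_1$.

By Lemma \ref{lem:grh}, with $c\nu$ in place of $c$, the non-principal characters with $l\le R$ contribute
\[
\prec c^{O(\epsilon)}EH\sum_{\nu kr\le R}\frac1{\nu kr^{1-\epsilon}}\prec c^{O(\epsilon)}EH .
\]
For $l>R$ the non-principal part of $\one_{l\mid m-n}$ is $-\pi(l)\ll Xl^{\epsilon-1}$, and $\nu^{-1}r^{\epsilon-1}\ll Xl^{\epsilon-1}$. These terms of (\ref{eq:switch}) therefore add up to $\prec HX^2/R\ll1$. By (\ref{eq:trivial}) and (\ref{eq:pointwise}), both they and $P_0$ contribute $\prec EH$.
\end{proof}

We now split $\Delta_w$ in (\ref{eq:Delta}) into $P_0$, $P_1$ and the remainder. For the remainder we move the line to $\sigma=\epsilon$ when $c\le Q/\sqrt H$, and leave it in place otherwise. Its contribution to $\cB_g[\Delta]$ is
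\[
\prec E\sum_{c\ge1}c^{O(\epsilon)}\min(H,Q^2/c^2)\prec E\min(Q\sqrt H,Q^2).
\]
Since $\sum_{(c,mn)=1}\mu(c)c^{-w}P_0=1$, the term $P_0$ contributes $W(1/Q)=0$ to (\ref{eq:Delta}). Summing $P_1$ over $c$ gives
\[
\Omega_w(m,n)=h^{1-w}\zeta(2-w)\prod_p\omega_p\big(v_p(m),v_p(n)\big),
\]
where $\omega_p(0,0)=(1-p^{-w})\theta_p$ and $\omega_p(i,j)=\lambda_p(i,j)$ otherwise. Consequently, on any line $1<\sigma<2$,
\begin{equation}\label{eq:afterswitch}
\cB_g[\Delta]=\frac1{2\pi i}\int_{(\sigma)}\widetilde W(w)Q^w\cB_g[\Omega_w]\,dw+O_\prec\big(E\min(Q\sqrt H,Q^2)\big).
\end{equation}

\subsection{The polar terms}
Put
\[
\mathcal D_p=\sum_{i,j\ge0}\frac{a(p^i)b(p^j)\omega_p(i,j)}{p^{iz_1+jz_2}},\qquad
\cH(z_1,z_2;w)=\prod_p\frac{\mathcal D_p}{F_p(z_1)G_p(z_2)}.
\]
By Mellin inversion,
\begin{equation}\label{eq:double}
\cB_g[\Omega_w]=\frac{\zeta(2-w)}{(2\pi i)^2}\int_{(2)}\int_{(2)}\widetilde g_w(z_1,z_2)F(z_1)G(z_2)\cH(z_1,z_2;w)\,dz_1\,dz_2 .
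\end{equation}
Write $u_j=\Re z_j+\kappa$ and consider the region
\begin{equation}\label{eq:region}
1<\sigma<2,\qquad u_1,u_2>\max(\tfrac12,\sigma-1),\qquad u_1+u_2>\sigma .
\end{equation}
Comparing each $\omega_p(i,j)$ with $1$, we find there that
\[
\mathcal D_p-F_p(z_1)G_p(z_2)\ll p^{-\sigma}+p^{\sigma-3}+p^{\sigma-2-u_1}+p^{\sigma-2-u_2}+p^{\sigma-1-u_1-u_2}.
\]
So $\cH$ is holomorphic in (\ref{eq:region}), and bounded away from the boundary.

In this region the only poles of $F$ and $G$ are simple ones at $z_1=1-\alpha$ and $z_2=1-\beta$. Call their residues $r_\alpha$ and $r_\beta$; they are $\prec1$. Define
\[
\mathcal P_g(\alpha,\beta)=\frac{r_\alpha r_\beta}{2\pi i}\int_{(\sigma)}\widetilde W(w)Q^w\zeta(2-w)\cH(1-\alpha,1-\beta;w)\,\widetilde g_w(1-\alpha,1-\beta)\,dw .
\]
By (\ref{eq:region}) any line $1<\sigma<2-d$ may be used here, where $d=\Re(\alpha+\beta)-2\kappa\in[0,\frac12)$. We claim that
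\begin{equation}\label{eq:blockfinal}
\cB_g[\Delta]=\sum_{\alpha\in A,\ \beta\in B}\mathcal P_g(\alpha,\beta)+O_\prec\big(E\min(Q\sqrt H,Q^2)\big).
\end{equation}

Suppose first that $H\le Q^2$. Take $\sigma=1+\epsilon$ in (\ref{eq:afterswitch}), and move both lines in (\ref{eq:double}) to $\frac12-\kappa+\epsilon$. By (\ref{eq:lind}) and (\ref{eq:mellin}), the new double integral is $\prec E$. A term with a residue in just one variable is $\prec EX^{1/2}U\ll E\sqrt H$. The terms with two residues give the $\mathcal P_g(\alpha,\beta)$, and (\ref{eq:blockfinal}) follows.

If $H>Q^2$, take $\sigma=2-\epsilon$ in (\ref{eq:afterswitch}). The bound (\ref{eq:pointwise}) for $P_1$ also holds for $\Omega_w$, so the integral is $\prec EQ^2$ by (\ref{eq:trivial}). On the line $\sigma=2-d-\epsilon$, the bound (\ref{eq:mellin}) gives $\mathcal P_g(\alpha,\beta)\prec EQ^2U^d\ll EQ^2$. So (\ref{eq:blockfinal}) holds in this case too.

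We now sum $\mathcal P_g(\alpha,\beta)$ over all blocks, on the line $\sigma=2-d-\epsilon$, where the sum converges absolutely. The function $\eta(h)=\sum_{H\ge1}V(h/H)$ is $0$ for $h\le\frac12$ and $1$ for $h\ge1$. In the coordinates $h=|x-y|$ and $u=\log|x/y|$ we find that
\[
\sum_g\widetilde g_w(1-\alpha,1-\beta)=I(\alpha,\beta)\int_0^\infty\eta(h)h^{1-w-\alpha-\beta}\,dh,
\]
where
\[
I(\alpha,\beta)=\sum_\pm\int_{-\infty}^\infty\cK(\pm e^u)\,\big|e^{u/2}\mp e^{-u/2}\big|^{\alpha+\beta-1}e^{u(\beta-\alpha)/2}\,du .
\]
By (\ref{eq:K}), $I(\alpha,\beta)\ll T^{1-2\kappa}$. The $h$-integral is $(w+\alpha+\beta-2)^{-1}$ plus an entire function which is bounded in vertical strips. Moving the line to $\sigma=1+\epsilon$ gives
\begin{equation}\label{eq:polarsum}
\sum_g\mathcal P_g(\alpha,\beta)=\widetilde W(2-\alpha-\beta)Q^{2-\alpha-\beta}\,\mathfrak S(\alpha,\beta)\,\zeta(\alpha+\beta)I(\alpha,\beta)+O_\prec(QT^{1-2\kappa}),
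\end{equation}
with
\[
\mathfrak S(\alpha,\beta)=r_\alpha r_\beta\,\cH(1-\alpha,1-\beta;2-\alpha-\beta).
\]

\subsection{Residue identity}\label{sect:res}
It remains to recognize (\ref{eq:polarsum}) as a one-swap term. Fix $\alpha\in A$ and $\beta\in B$. Let $A'=A-\{\alpha\}+\{-\beta\}$ and $B'=B-\{\beta\}+\{-\alpha\}$, and let $Z_p'$ and $\mathcal A_p'$ be the local factors belonging to $(A',B';C,D)$. Put
\[
\mathcal G=\frac12\sum_{\fa=0,1}\int_{-\infty}^\infty\Psi_\fa(t)\cX_\fa(\alpha+it)\cX_\fa(\beta-it)\,dt
\]
and
\[
\mathcal M(w)=\sum_{q\ge1}\frac{\varphi^*(q)\cZ_q(A',B';C,D)}{q^w}
=Z_\zeta(A',B';C,D)\prod_pZ_p'\Big(\mathcal A_p'+\sum_{v\ge1}\frac{\varphi^*(p^v)}{p^{vw}}\Big).
\]
The factor at $p$, multiplied by $1-p^{1-w}$, is
\[
(1-p^{1-w})Z_p'\mathcal A_p'+Z_p'\,(p^{1-w}-2p^{-w}+p^{-2w}).
\]
By (\ref{eq:Zp}), $\mathcal M(w)/\zeta(w-1)$ is therefore holomorphic and $\ll Y^\epsilon$ for $\Re w\ge1+\Re(\alpha+\beta)+\epsilon$. Each parity occurs $\frac12\varphi^*(q)+O(1)$ times. So the term $S=\{\alpha\}$, $S'=\{\beta\}$ of $\langle\cR_{\chi,t}\rangle$ equals
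\begin{equation}\label{eq:oneswap}
\widetilde W(2-\alpha-\beta)Q^{2-\alpha-\beta}\,\mathcal G\operatorname*{Res}_{w=2}\mathcal M(w)+O_\prec(QT^{1-2\kappa}).
\end{equation}

\begin{lemma}\label{lem:residue}
We have
\[
\zeta(\alpha+\beta)I(\alpha,\beta)=\zeta(1-\alpha-\beta)\,\mathcal G,\qquad
\operatorname*{Res}_{w=2}\mathcal M(w)=\zeta(1-\alpha-\beta)\,\mathfrak S(\alpha,\beta).
\]
\end{lemma}

\begin{proof}
Write $x=\alpha+\beta$. In terms of Euler's beta function,
\begin{align*}
\int_{-\infty}^\infty|e^{u/2}-e^{-u/2}|^{x-1}e^{u(\beta-\alpha)/2}du&=\mathrm B(\tfrac12-\alpha,x)+\mathrm B(\tfrac12-\beta,x),\\
\int_{-\infty}^\infty(e^{u/2}+e^{-u/2})^{x-1}e^{u(\beta-\alpha)/2}du&=\mathrm B(\tfrac12-\alpha,\tfrac12-\beta).
\end{align*}
Multiply these by $\zeta(x)/\zeta(1-x)=2(2\pi)^{x-1}\Gamma(1-x)\sin\frac{\pi x}2$. By the reflection formula the results are
\[
2(2\pi)^{x-1}\Gamma(\tfrac12-\alpha)\Gamma(\tfrac12-\beta)\times
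\begin{cases}\cos\frac\pi2(\alpha-\beta),\\ \sin\frac\pi2(\alpha+\beta),\end{cases}
\]
and by (\ref{eq:X}) these are $\frac12\big(\cX_0(\alpha)\cX_0(\beta)\pm\cX_1(\alpha)\cX_1(\beta)\big)$. Replace $(\alpha,\beta)$ by $(\alpha+it,\beta-it)$, integrate against $\Psi_\pm(t)$, and add. This proves the first identity.

For the second, note that
\[
Z_\zeta(A',B';C,D)=\zeta(1-x)\,r_\alpha r_\beta\,Z_\zeta(A-\{\alpha\},B-\{\beta\};C,D).
\]
The last factor is an absolutely convergent Euler product. The residue $r_\alpha$ is a quotient of zeta values whose formal Euler factor is $(1-1/p)F_p(1-\alpha)$, and similarly for $r_\beta$. It is therefore enough to show that, at $z_1=1-\alpha$, $z_2=1-\beta$ and $w=2-x$,
\begin{equation}\label{eq:local}
\mathcal D_p=\frac{1-p^{1-w}}{1-1/p}\,(\mathcal A_p'+\varsigma_p),\qquad
\varsigma_p=\sum_{v\ge1}\frac{\varphi^*(p^v)}{p^{2v}}=\frac1p-\frac1{p^2}-\frac1{p^3}.
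\end{equation}
A direct calculation gives
\[
\omega_p(0,0)-\lambda_p(0,0)=\frac{1-p^{1-w}}{1-1/p}\,\varsigma_p .
\]
This accounts for the term $\varsigma_p$, so we may now replace $\omega_p$ by $\lambda_p$ in $\mathcal D_p$.

For every $i\ge0$,
\[
\sum_{j\ge0}\frac{\lambda_p(i,j)}{p^j}=(1-\xi^i)+\Big(1-\frac{1-\xi}{p-1}\Big)\xi^i+\frac{1-\xi}{p-1}\,\xi^i=1 .
\]
Also $\lambda_p(i+1,j+1)=p^{1-x}\lambda_p(i,j)$. Hence, for $k\ge l\ge0$,
\begin{equation}\label{eq:kl}
p^{k\alpha+l\beta}\sum_{i\ge k,\ j\ge l}\frac{\lambda_p(i,j)}{p^{i+j}}
=\frac{p^{(k-l)\alpha-k}}{1-1/p}
=\frac{1-p^{1-w}}{1-1/p}\sum_{v\ge\max(k,l)}p^{(v-k)\beta+(v-l)\alpha-v}.
\end{equation}
By symmetry the two outer expressions also agree when $k<l$.

Let $a_0$ and $b_0$ be the coefficients that remain when $\alpha$ is removed from $A$ and $\beta$ from $B$. Then $a(p^i)p^{i\alpha}=\sum_{k\le i}a_0(p^k)p^{k\alpha}$, while the coefficient at $p^v$ belonging to $(A',C)$ is $\sum_{k\le v}a_0(p^k)p^{(v-k)\beta}$. The corresponding formulas hold for $b$. Multiply (\ref{eq:kl}) by $a_0(p^k)b_0(p^l)$ and sum over $k$ and $l$. The left side becomes $\mathcal D_p$, with $\lambda_p$ in place of $\omega_p$. The right side becomes $\frac{1-p^{1-w}}{1-1/p}\mathcal A_p'$. This proves (\ref{eq:local}).
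\end{proof}

By Lemma \ref{lem:residue} the main terms of (\ref{eq:polarsum}) and (\ref{eq:oneswap}) coincide. Since $QT^{1-2\kappa}\le(Q^2T)^{1-2\kappa}$, Theorem \ref{theo:ratios} now follows from (\ref{eq:start}), (\ref{eq:total}) and (\ref{eq:blockfinal}). \qed

\subsection{Numerators on the critical line}

\begin{theorem}\label{theo:line}
Suppose that $\alpha_1,\dots,\alpha_k\in A$ and $\beta_1,\dots,\beta_k\in B$ are purely imaginary, and that all of the other shifts are as in Theorem \ref{theo:ratios}. Then
\[
\langle\mathcal L_{\chi,t}\rangle=\langle\cR_{\chi,t}\rangle+O\big(Y^{O(1)}(Q^2T)^{1-2\kappa+\epsilon}(QT)^{k\kappa}\big).
\]
\end{theorem}

\begin{remark}
For $T=1$ the error is $Q^{2-(4-k)\kappa+\epsilon}$. This saves a power when $k\le3$, while the terms with up to $k$ swaps are of size $Q^2$. The case $k=3$ with no other factors is the sixth moment of \cite{CIS}, which was proved there without GRH.
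\end{remark}

\begin{proof}
Let $\mathcal E(z)$ be $\langle\mathcal L_{\chi,t}-\cR_{\chi,t}\rangle$ with $\alpha_j,\beta_j$ replaced by $\alpha_j+z,\beta_j+z$ for $j\le k$. By Lemma \ref{lem:sym} it is holomorphic in $|\Re z|\le\kappa$, and for fixed $Q$ and $T$ it has polynomial growth. On $\Re z=\kappa$, Theorem \ref{theo:ratios} gives
\[
\mathcal E(z)\ll(Y+|z|)^{O(1)}(Q^2T)^{1-2\kappa+\epsilon}.
\]
On $\Re z=-\kappa$ we use Lemma \ref{lem:sym} to exchange $\alpha_j+z$ with $-\beta_j-z$ for every $j\le k$. The new shifts have real part $\kappa$, and the weight is multiplied by
\[
\prod_{j\le k}q^{-\alpha_j-\beta_j-2z}\cX_\fa(\alpha_j+z+it)\cX_\fa(\beta_j+z-it).
\]
By Section \ref{sect:weights}, Theorem \ref{theo:ratios} then gives the same bound multiplied by $(QT)^{2k\kappa}$. The three lines theorem, applied to $e^{z^2}\mathcal E(z)$, completes the proof.
\end{proof}

\section{Correlations of the zeros}

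\subsection{Averages of logarithmic derivatives}
As in \cite{CS}, let
\begin{align*}
J_{\chi,t}(A;B)&=\prod_{\alpha\in A}\frac{L'}L(\tfrac12+it+\alpha,\chi)\prod_{\beta\in B}\frac{L'}L(\tfrac12-it+\beta,\overline\chi),\\
J^*_{\chi,t}(A;B)&=\prod_{\alpha\in A}\frac{\partial}{\partial\alpha}\prod_{\beta\in B}\frac{\partial}{\partial\beta}\,\cR_{\chi,t}(A,B;C,D)\Big|_{C=A,\ D=B}.
\end{align*}
For the trivial character, $J^*_{\chi,t}$ is the function which Conrey and Snaith expand explicitly in \cite[Theorem 7]{CS}.

\begin{theorem}\label{theo:J}
If the real parts of the elements of $A$ and $B$ lie in $[\kappa,\kappa_1]$, then
\[
\langle J_{\chi,t}(A;B)\rangle=\langle J^*_{\chi,t}(A;B)\rangle+O\big(Y^{O(1)}(Q^2T)^{1-2\kappa+\epsilon}\big).
\]
\end{theorem}

\begin{proof}
The operation which turns $\cR_{\chi,t}$ into $J^*_{\chi,t}$ turns $\mathcal L_{\chi,t}$ into $J_{\chi,t}$. Apply Cauchy's estimate, on circles of radius $\epsilon$, to the holomorphic error term of Theorem \ref{theo:ratios}.
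\end{proof}

\subsection{$n$-correlation via the ratios theorem}
Let $f(x_1,\dots,x_n)$ be holomorphic and rapidly decreasing in the region $|\Im x_j|\le\kappa$. We write $\|f\|$ for the supremum there of $(1+|x|)^{c_n}|f(x)|$, where $c_n$ is a sufficiently large constant.

\begin{theorem}\label{theo:corr}
Let $n\ge1$ and $0<\kappa<\frac14$. Then
\begin{multline*}
\Big\langle\sum_{j_1,\dots,j_n}f(\gamma_{j_1}-t,\dots,\gamma_{j_n}-t)\Big\rangle\\
=\frac1{(2\pi)^n}\sum_{K+L+M=\{1,\dots,n\}}\int\Big\langle J^*_{\chi,t}(ix_K;-ix_L)\prod_{m\in M}\ell_\chi(t+x_m)\Big\rangle f(x)\,dx\\
+O\big(\|f\|(Q^2T)^{1-2\kappa+\epsilon}\big).
\end{multline*}
Here $K,L,M$ are disjoint and $x_K=\{x_j:j\in K\}$. The variable $x_j$ runs from left to right along $\Im x_j=-\kappa$, $\kappa$ or $0$, according as $j$ lies in $K$, $L$ or $M$.
\end{theorem}

\begin{remark}
The sum over distinct indices follows by M\"obius inversion over the set partitions of $\{1,\dots,n\}$. It has the same error term, because identifying some of the variables does not increase the size of $f$.
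\end{remark}

\begin{proof}
We use the contour argument of \cite{CS}. For a function of one variable, Cauchy's theorem gives
\[
\sum_jf(\gamma_j-t)=\frac1{2\pi}\Big(\int_{\Im x=-\kappa}-\int_{\Im x=\kappa}\Big)\frac{L'}L(\tfrac12+it+ix,\chi)f(x)\,dx .
\]
On the upper line, (\ref{eq:fe}) gives
\[
-\frac{L'}L(\tfrac12+it+ix,\chi)=\frac{L'}L(\tfrac12-it-ix,\overline\chi)+\ell_\chi(t+x),
\]
and the integral containing $\ell_\chi$ may be moved to the real axis. Doing this in each variable yields the stated formula exactly, with $J_{\chi,t}$ in place of $J^*_{\chi,t}$.

For fixed $x$, expand $\prod_{m\in M}\ell_\chi(t+x_m)$ and absorb the powers of $\log(q/Q)$ into $W$. By Section \ref{sect:weights} we obtain admissible weights, at the cost of $(2+|x|)^{O(1)}(QT)^\epsilon$. Now apply Theorem \ref{theo:J} and integrate its error term against $|f(x)|$.
\end{proof}

On the scale of the mean spacing this becomes the following.

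\begin{corollary}\label{cor:band}
Let $f_0(x)=\int_{\mathbb R^n}\phi(\xi)e^{2\pi ix\cdot\xi}\,d\xi$, where $\phi$ is smooth and supported in $\sum|\xi_j|\le2\varrho$. For $QT\ge3$ and $f(x)=f_0\big(\frac{\log QT}{2\pi}x\big)$, the formula of Theorem \ref{theo:corr} holds with the error term
\[
O\bigg((Q^2T)^{1+\epsilon}\Big(\frac{(QT)^{\varrho}}{Q^2T}\Big)^{1/2}\bigg).
\]
\end{corollary}

\begin{proof}
We have $\|f\|\ll(QT)^{2\varrho\kappa}$. Take $\kappa$ close to $\frac14$.
\end{proof}

The range of Rudnick and Sarnak is $\varrho<1$. The corollary saves a power for $\varrho<2$ when $T$ is bounded, and for $\varrho<1+\frac1{1+b}$ when $T=Q^b$.

\section{Examples}

\subsection{Two $L$-functions over two}
When each of $A,B,C,D$ has one element,
\[
\cR_{\chi,t}=\cZ_q(\alpha,\beta;\gamma,\delta)+q^{-\alpha-\beta}\cX_\fa(\alpha+it)\cX_\fa(\beta-it)\,\cZ_q(-\beta,-\alpha;\gamma,\delta).
\]
Take $T=1$ and let $\alpha,\beta$ be purely imaginary. Theorem \ref{theo:line} gives the error $O(Q^{2-3\kappa+\epsilon})$. So the conjectured error $O(Q^{3/2+\epsilon})$ holds for fixed $\gamma,\delta$ with real parts in $[\frac16,\frac14)$.

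\subsection{Pair correlation}
The function $J^*_{\chi,t}(A;B)$ vanishes if exactly one of $A,B$ is empty. Differentiating the preceding formula, with $x=\alpha+\beta$, we find that
\[
J^*_{\chi,t}(\alpha;\beta)=\Big(\frac{\zeta'}\zeta\Big)'(1+x)-B_q(x)
+q^{-x}\cX_\fa(\alpha+it)\cX_\fa(\beta-it)\,\zeta(1+x)\zeta(1-x)A_q(x),
\]
where
\begin{align*}
A_q(x)&=\prod_{p\nmid q}\frac{(1-p^{-1-x})(1-2p^{-1}+p^{-1-x})}{(1-p^{-1})^2}\ \prod_{p\mid q}\frac{(1-p^{-1-x})(1-p^{-1+x})}{(1-p^{-1})^2},\\
B_q(x)&=\sum_p\Big(\frac{\log p}{p^{1+x}-1}\Big)^2+\sum_{p\mid q}\frac{\log^2p}{p^{1+x}-1}.
\end{align*}
Since $A_q(x)=1+O_q(x^2)$, the function $J^*_{\chi,t}(iu;-iv)$ has a simple pole at $u=v$, with principal part $\ell_\chi(t+v)/(i(u-v))$. Move the contours of Theorem \ref{theo:corr} to the real axis. The two half-residues add up to $\frac1{2\pi}\int\langle\ell_\chi(t+u)\rangle f(u,u)\,du$. By the case $n=1$, this is the contribution of $j_1=j_2$. Hence
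\[
\Big\langle\sum_{j_1\ne j_2}f(\gamma_{j_1}-t,\gamma_{j_2}-t)\Big\rangle
=\frac1{(2\pi)^2}\iint_{\mathbb R^2}\langle R_{\chi,t,2}(u,v)\rangle f(u,v)\,du\,dv+O\big(\|f\|(Q^2T)^{1-2\kappa+\epsilon}\big),
\]
where
\[
R_{\chi,t,2}(u,v)=\ell_\chi(t+u)\ell_\chi(t+v)+J^*_{\chi,t}(iu;-iv)+J^*_{\chi,t}(iv;-iu)
\]
is regular at $u=v$. This is the formula of Bogomolny and Keating for the present family, oscillating term included.

\end{document}
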